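# A linear bound in Bremner's conjecture and polynomial additive rigidity for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the $x$-coordinates of $N$ rational points on an elliptic curve over $\mathbb Q$ form an arithmetic progression, we show that at least $cN-1$ of the points are linearly independent, where $c>0$ is absolute. The best previous lower bound had order $\log N$. The theorem holds for curves mapping to abelian varieties over number fields of bounded degree. Over arbitrary fields of characteristic zero we obtain bounds polynomial in the rank for arithmetic progressions, geometric progressions and sets of large additive energy.

## 1. Introduction

### Previous results

Bremner [Br] observed that rational points of an elliptic curve whose $x$-coordinates are in arithmetic progression tend to be linearly independent. He conjectured that a long progression forces a large rank.

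Garcia-Fritz and Pasten [GP1] proved that a progression coming from a group of rank $r$ has length $N\le c^{1+r}$. The uniform Mordell–Lang theorem of Gao, Ge and Kühne [GGK] makes $c$ independent of the curve (see [GP2]). Harrison, Mudgal and Schmidt [HMS] proved this bound with an effective constant, and also for geometric progressions and other patterns. Further patterns are treated in [GP2].

For an abelian variety $A$, a finite morphism $f:A\to\mathbb P^n$ and a subgroup $\Gamma$ of rank $r$, Choi [Ch] proved that every finite $X\subset f(\Gamma)\cap\mathbb A^n$ satisfies
$$E(X):=\#\{(a,b,a',b')\in X^4:a+b=a'+b'\}\le c^{1+r}|X|^2 .$$

All these bounds are exponential in $r$, because they pass through quantitative Mordell–Lang theorems. They guarantee only about $\log N$ independent points in a progression of length $N$. I know of no earlier uniform subexponential bound, even for elliptic curves over $\mathbb Q$.

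### New results

Let $k$ be an algebraically closed field of characteristic $0$. Consider the following data over $k$:

* an abelian variety $A$ of dimension $g$ with an ample line bundle $L$;
* a smooth connected projective curve $C$ with nonconstant morphisms $\iota:C\to A$ and $\varphi:C\to\mathbb P^1$, where $\deg\iota^*L\le d$ and $\deg\varphi\le d$;
* a set $S\subset\{1,\dots,N\}$ and points $P_i\in C(k)$ for $i\in S$.

Let $r$ be the rank of the group generated by the points $\iota(P_i)$.

**Theorem A.** *Suppose that all the data are defined over a number field $K$, and that $\varphi(P_i)=a+ib$ with $b\neq0$. Then*
$$|S|\ll_{g,d,[K:\mathbb Q]}(r+1)^{1/3}N^{2/3}.$$
*In particular, if $S=\{1,\dots,N\}$ then $N\ll_{g,d,[K:\mathbb Q]} r+1$.*

Taking $C=A$ to be an elliptic curve and $\varphi=x$ gives the statement in the abstract. Since $N$ points generate a group of rank at most $N$, the conclusion $r\ge cN-1$ cannot be improved except in the constant.

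**Theorem B.** *Over any $k$, if $\varphi(P_i)=a+ib$ with $b\ne0$, then*
$$|S|\ll_{g,d}(r+1)\sqrt N.$$
*In particular, if $S=\{1,\dots,N\}$ then $N\ll_{g,d}(r+1)^2$.*

**Theorem C.** *Over any $k$, if $S=\{1,\dots,N\}$ and the values $\varphi(P_i)=aq^i$ are distinct, then $N\ll_{g,d}(r+2)^2\log^2(r+2)$.*

**Corollary D.** *Let $f:A\to\mathbb P^n$ be finite onto its image, let $\Gamma\subset A(k)$ have rank $r$, and let $X\subset f(\Gamma)\cap\mathbb A^n$ be finite. There is a constant $c$, depending only on $g$ and the degree of $f^*\mathcal O(1)$, with the following properties.*

1. *An arithmetic progression of length $N$ in $\mathbb A^n$ contains at most $c(r+1)\sqrt N$ points of $X$.*
2. *If $\kappa\ge2$ and $E(X)\ge|X|^3/\kappa$ (for instance, if $|X+X|\le\kappa|X|$), then*
$$|X|\le\big(\kappa(r+1)\big)^{c(\log\kappa)^6}.$$

In the situation of (2), Choi's theorem gives $|X|\le\kappa c^{1+r}$. Our bound is polynomial in $r$ for fixed $\kappa$, while his remains stronger for fixed $r$ and large $\kappa$. We do not make the constants explicit. We also do not settle whether progressions over $\mathbb Q$ have bounded length independently of the rank.

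### Method

We use no Mordell–Lang theorem, and instead bound the rank of the Néron–Tate Gram matrix directly. Positivity of local energies gives a Bessel inequality, which bounds the eigenvalues of this matrix from above (§2). The gap principle of [GGK] bounds its trace from below (§4).

The obstacle is the contribution of the primes dividing the differences $i-j$. Over number fields we show that the heights are large enough to absorb it (§5). Over general fields we control it by a second positivity argument, averaging over differences of the form $i-j=mn$ (§6).

**Notation.** We write $h$ for the absolute logarithmic Weil height. The height of a polynomial is that of its projective coefficient vector. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends a standard one on $\mathbb Q$, and $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Discs are taken over the completed algebraic closure $\mathbb C_v$.

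A real symmetric matrix is *positive* if it is positive semidefinite, and $G\le J$ means that $J-G$ is positive. The entrywise product $G\circ T$ of positive matrices is positive.

## 2. An identity for the height pairing

In this section $C$ is a curve of positive genus over a number field $K$, which we enlarge freely, and $\varphi:C\to\mathbb P^1$ has degree $e\ge2$. Let $x_i\in K$ be finitely many distinct numbers that are not branch values. Choose $P_i\in\varphi^{-1}(x_i)$ and put
$$D_i=eP_i-\varphi^*(x_i),\qquad J_{ij}=\frac{\langle D_i,D_j\rangle}{e(e-1)},$$
where $\langle\ ,\ \rangle$ is the Néron–Tate pairing on the Jacobian.

We say that $\varphi$ *splits* over an open disc if its analytic preimage is a disjoint union of $e$ *sheets*, each mapped isomorphically onto the disc. Consider radii $\rho_{i,v}\in(0,1]$, equal to $1$ for almost all $v$, and the discs $\Delta_{i,v}=\{|x-x_i|_v<\rho_{i,v}\}$. We call the radii *admissible* if:

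* $\varphi$ splits over every $\Delta_{i,v}$;
* for each infinite $v$, the discs are pairwise disjoint and have radius at most $1/2$;
* for each finite $v$, any two of the discs are equal or disjoint.

Put $\beta_i=\sum_vn_v\log(1/\rho_{i,v})>0$.

**Proposition 1.** *For admissible radii there are positive matrices $B$ and $\Pi_v$ (for $v$ finite) such that*
$$J_{ii}+B_{ii}=\beta_i,\tag{1}$$
$$J_{ij}+B_{ij}+\sum_{v\nmid\infty}n_v\,\Pi_v(i,j)\log^+\frac{\rho_{i,v}}{|x_i-x_j|_v}=0\qquad(i\ne j).\tag{2}$$
*Moreover $\Pi_v(i,i)=1$, and $\Pi_v(i,j)=0$ unless $\Delta_{i,v}=\Delta_{j,v}$.*

*Proof.* We use the standard description of Néron's local pairings [Gr, Zh]. There are symmetric kernels $g_v(P,Q)$, defined for $P\ne Q$ and recalled below, whose bilinear extensions to degree-zero divisors with disjoint supports satisfy
$$g_v(D,\operatorname{div}f)=-\log|f(D)|_v,\qquad \sum_vn_vg_v(D,D')=-\langle D,D'\rangle.\tag{3}$$

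Let $Z$ be the union of the fibres over the $x_i$. For $P\in Z$ define
$$g_v(P,P)=\lim_{Q\to P}\big(g_v(P,Q)+\log|\varphi(P)-\varphi(Q)|_v\big).$$
The first formula in (3) then holds for every degree-zero $D$ supported on $Z$, if $f(P)$ is read as the leading coefficient of $f$ in the parameter $\varphi-\varphi(P)$. By the product formula, the second holds for all degree-zero $D,D'$ supported on $Z$ (cf. [Gr, §5]).

Fix $v$. For $P\in Z$ over $x_i$, let $U_P$ be the sheet over $\Delta_{i,v}$ containing $P$, and put $\rho_P=\rho_{i,v}$. Define a kernel $b_v$ on $Z$ by
$$g_v(P,Q)=b_v(P,Q)+\begin{cases}\log\rho_P&\text{if }P=Q,\\ \log\big(\rho_P/|\varphi(P)-\varphi(Q)|_v\big)&\text{if }P\ne Q,\ U_P=U_Q,\\ 0&\text{if }U_P\ne U_Q.\end{cases}\tag{4}$$
We claim that $\sum a_Pa_Qb_v(P,Q)\ge0$ whenever the $a_P$ are real and $\sum a_P=0$.

*Infinite $v$.* Here $g_v$ is the Arakelov Green function, with singularity $-\log|z-w|$. The sheets $U_P$ are pairwise disjoint. For $0<s<1$, let $\nu_P$ be the uniform probability measure on the circle $|\varphi-\varphi(P)|=s\rho_P$ in $U_P$.

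Off the diagonal, the Laplacian of $g_v$ in either variable is a fixed smooth form. Subtract local potentials of this form and apply the mean value property. This gives constants $c_P$ such that
$$\iint g_v\,d\nu_P\,d\nu_Q=g_v(P,Q)-\delta_{PQ}\log(s\rho_P)+c_P+c_Q.$$
The measure $\sum a_P\nu_P$ has mass zero, so its energy is a positive multiple of the Dirichlet integral of its potential, and is nonnegative. The terms $c_P+c_Q$ cancel in this energy. Letting $s\to1$ proves the claim.

*Finite $v$.* Let $\Sigma$ be the minimal skeleton of the Berkovich curve, with retraction $\tau$. The complement of $\Sigma$ is a disjoint union of open unit discs. As the genus is positive, every open disc in the curve lies in one of them [BPR, §§3–4]. The intersection formula on a semistable model reads
$$g_v(P,Q)=i_v(P,Q)+g_\Sigma(\tau P,\tau Q).$$
Here $g_\Sigma$ is a Green function of the metrized graph, so it is positive on vectors of sum zero. The term $i_v(P,Q)$ equals $-\log|z(P)-z(Q)|_v$ if $P,Q$ lie in one unit disc with coordinate $z$, and is $0$ otherwise.

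An injective analytic map between non-archimedean discs multiplies all distances by a constant. Hence each $U_P$ is an open subdisc of its unit disc, and
$$b_v(P,Q)=i'(P,Q)+g_\Sigma(\tau P,\tau Q).$$
Here $i'(P,Q)=-\log\operatorname{diam}_z(U_P\cup U_Q)$ if $P,Q$ lie in one unit disc, and $i'(P,Q)=0$ otherwise. This includes the case $P=Q$.

For $t>0$ the relation $i'(P,Q)\ge t$ is symmetric and transitive, so its indicator matrix is positive. Integrating over $t$ shows that $i'$ is positive. This proves the claim.

Finally, put
$$B_{ij}=\frac{\sum_vn_vb_v(D_i,D_j)}{e(e-1)},\qquad \Pi_v(i,j)=\frac{\sum_U\deg(D_i|_U)\deg(D_j|_U)}{e(e-1)},$$
where $U$ runs over the distinct sheets at $v$. The sum over $v$ has finitely many nonzero terms, and these matrices are positive. The squares of the coefficients of $D_i$ sum to $e(e-1)$. So $\Pi_v(i,i)=1$, and (1) and (2) follow from (3) and (4). ∎

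**Corollary 2 (Bessel inequality).** *Suppose that the radii are admissible and that the discs are pairwise disjoint at every place. If $0\le G\le J$, then*
$$\sum_i G_{ii}/\beta_i\le\operatorname{rank}G.$$

*Proof.* The sum over $v$ in (2) vanishes, so $G\le J\le\operatorname{diag}(\beta_i)$. Thus the eigenvalues of $(G_{ij}/\sqrt{\beta_i\beta_j})$ lie in $[0,1]$, and its trace is at most its rank. ∎

## 3. Normalization and a plane model

We return to the data of §1. From now on, implied constants and the word "bounded" refer to $g$ and $d$, and also to $[K:\mathbb Q]$ in the proof of Theorem A. Put $R=r+1$.

**Reduction to $\overline{\mathbb Q}$.** The data are defined over a finitely generated $\overline{\mathbb Q}$-algebra. After localizing, we obtain a polarized abelian scheme, a smooth family of connected curves, morphisms $\iota,\varphi$ and sections $P_i$, with the differences $\varphi(P_i)-\varphi(P_j)$ invertible. Specializing at a closed point preserves the degrees and the progression, and cannot increase $r$. So we assume $k=\overline{\mathbb Q}$.

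**Normalization.** We make the following changes. All degrees remain bounded.

1. Translate $\iota$ by one of the points $-\iota(P_i)$, and replace $A$ by the abelian subvariety generated by $\iota(C)$. Its degree is bounded [GGK, Lemma 2.5].
2. Compose $\iota$ with an isogeny of bounded degree under which $L$ descends to a principal polarization [GGK, Lemma 2.2].
3. Replace $C$ by the normalization of its image in $A\times\mathbb P^1$. Its genus is positive, so $e:=\deg\varphi\ge2$.
4. The sum of $\iota$ over a fibre of $\varphi$ is constant, since every morphism $\mathbb P^1\to A$ is constant. Translate $\iota$ so that this sum is $0$.

The points $\iota(P_i)$ now generate a group of rank at most $R$, and $\iota_*D_i=e\,\iota(P_i)$.

Embed $A$ in projective space by the theta embedding attached to $\mathcal M$, the sixteenth power of a symmetric theta bundle. Let $\hat h=\hat h_{\mathcal M}$ and $h_A=\max(1,h_{\rm Fal}(A))$, using the stable Faltings height. By [DP, Prop. 3.9] and [Pa, Cor. 1.3],
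$$|h(z)-\hat h(z)|\ll h_A\qquad(z\in A(\overline{\mathbb Q})).\tag{5}$$

These constructions require adjoining only torsion points of bounded order and one $e$-division point. So in Theorem A the normalized data are defined over a number field of bounded degree.

**The Gram matrix.** The pullback $\mathcal M'$ of $\mathcal M$ by $\iota_*:\operatorname{Jac}C\to A$ is nef. Its eigenvalues relative to the theta polarization $\Theta$ are nonnegative, and by Poincaré's formula they sum to $\deg\iota^*\mathcal M$. Hence $(\deg\iota^*\mathcal M+1)\Theta-\mathcal M'$ is ample, and $\hat h(\iota_*D)\ll\langle D,D\rangle$ for all $D$ of degree zero.

Let $G$ be a sufficiently small constant multiple of the Néron–Tate Gram matrix of the points $\iota(P_i)$. Then
$$0\le G\le J,\qquad\operatorname{rank}G\le R,\qquad G_{ii}\gg\hat h(\iota P_i).\tag{6}$$

**A plane model.** The function field of $C$ is generated by $\varphi$ and the ratios $X_j/X_0$ of the coordinates of $\iota$, where $X_0$ is not identically zero on $C$. By the primitive element theorem, it is generated by $\varphi$ and one linear combination $\psi$ of these ratios with bounded integer coefficients.

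Let $F(X,Y)$ be the irreducible polynomial with $F(\varphi,\psi)=0$. It has bounded degree, $\deg_YF=e$, and $\deg_XF\ge1$.

Call $x\in\overline{\mathbb Q}$ *regular* if $F(x,Y)$ has $e$ distinct roots and $X_0$ has no zero on $\varphi^{-1}(x)$. All but boundedly many values are regular, and regular values are not branch values. We discard from $S$ the indices for which $\varphi(P_i)$ is not regular. Put $y_i=\psi(P_i)$. By (5),
$$h(y_i)\ll\hat h(\iota P_i)+h_A.\tag{7}$$

**Lemma 3.** *Let $\Phi(X,Y)$ be absolutely irreducible of bounded degree. Suppose that it vanishes at more than $(\deg\Phi)^2$ points whose coordinates have height at most $T$. Then $h(\Phi)\ll T+1$, and a nonzero scalar multiple of $\Phi$ is defined over the field generated by these points.*

*Proof.* Choose $(\deg\Phi)^2+1$ of the points. By Bézout's theorem, $\Phi$ spans the space of polynomials of degree at most $\deg\Phi$ vanishing at them. Apply Cramer's rule. ∎

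The next lemma is a form of Eisenstein's theorem.

**Lemma 4.** *Let $x_0$ be regular. There are radii $\rho_v\le1$, almost all equal to $1$ and at most $1/2$ at infinite places, such that $\varphi$ splits over each disc $|x-x_0|_v<\rho_v$ and*
$$\sum_vn_v\log(1/\rho_v)\ll h(F)+h(x_0)+1.$$

*Proof.* For a root $y_0$ of $F(x_0,Y)$, write
$$\frac{F(x_0+s,y_0+t)}{F_Y(x_0,y_0)}=t-\sum_{2a+b\ge2}c_{ab}s^at^b.$$
The heights of $y_0$ and of the $c_{ab}$ are $\ll h(F)+h(x_0)+1$.

Choose $\gamma_v\in\mathbb C_v$ with $|\gamma_v|_v=\kappa_v\max_{a,b}(1,|c_{ab}|_v)$, where $\kappa_v$ is $1$ at finite places and a large constant at infinite places. Substituting $s=\sigma/\gamma_v^2$ and $t=\tau/\gamma_v$ turns the equation $F=0$ into
$$\tau=\sum c_{ab}\gamma_v^{1-2a-b}\sigma^a\tau^b,$$
whose coefficients have absolute value at most $1/\kappa_v$.

This equation has an analytic solution $\tau(\sigma)$ on $|\sigma|_v<1$ with $\tau(0)=0$. Indeed, at finite places the formal solution has integral coefficients, and at infinite places the right side is a contraction of $|\tau|\le1$.

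Let $\rho_v$ be the minimum of $|\gamma_v|_v^{-2}$ over the $e$ roots $y_0$. The solutions lift to the normalization $C$ and give $e$ distinct sections of $\varphi$ over the disc. The map $\varphi$ is étale along a section, so two sections that meet must coincide. Hence $\varphi$ splits. ∎

## 4. Lower bounds for heights

We use the following case of the gap principle [GGK, Theorem 1.2].

> Let $V$ be an irreducible curve in an abelian variety $A'$ over $\overline{\mathbb Q}$ of dimension at least $2$, equipped with a symmetric ample line bundle. Suppose that $V-V$ generates $A'$. Then at most $c_2$ points of $V$ have Néron–Tate height at most $c_1\max(1,h_{\rm Fal}(A'))$. Here $c_1,c_2>0$ depend only on $\dim A'$ and $\deg V$.

We apply it to a curve of shifted pairs, as Garcia-Fritz and Pasten do with Mordell–Lang. Let $\mathbb G$ be $\mathbb G_a$ or $\mathbb G_m$, viewed inside $\mathbb P^1$. Call a translation $\tau$ of $\mathbb G$ *good* if there is no $x\in\mathbb G$ for which both $x$ and $\tau x$ are branch values of $\varphi$. All but boundedly many translations are good.

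**Lemma 5.** *There is $c=c(g,d)>0$ such that, for each good $\tau$, only boundedly many pairs $(P,Q)\in C^2$ satisfy*
$$\varphi(Q)=\tau\varphi(P),\qquad \hat h(\iota P)\le ch_A,\qquad\hat h(\iota Q)\le ch_A.$$

*Proof.* The curve $\varphi(Q)=\tau\varphi(P)$ has at most $e$ components. Let $W$ be the normalization of one of them. Its projections $p_1,p_2$ to $C$ are surjective of degree at most $e$. So its image $V$ in $A^2$ has bounded degree, and $W\to V$ has bounded fibres. Since $h_{\rm Fal}(A^2)=2h_{\rm Fal}(A)$, it suffices to show that $V-V$ generates $A^2$.

If it does not, there are invariant $1$-forms $\omega_1,\omega_2$ on $A$, not both zero, with $p_1^*\iota^*\omega_1=p_2^*\iota^*\omega_2$. Let $\eta$ be the invariant form $dx$ or $dx/x$ on $\mathbb G$. Then
$$u:=p_1^*\Big(\frac{\iota^*\omega_1}{\varphi^*\eta}\Big)=p_2^*\Big(\frac{\iota^*\omega_2}{\varphi^*\eta}\Big).$$
At a point of $W$ over $\mathbb G$, one of these two expressions is regular, because $\tau$ is good. Over $\mathbb P^1\setminus\mathbb G$ the form $\varphi^*\eta$ has poles, so $u$ vanishes there.

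Thus $u$ is a regular function with a zero on a complete curve, and $u=0$. Therefore $\iota^*\omega_1=\iota^*\omega_2=0$. As $\iota(C)-\iota(C)$ generates $A$, this forces $\omega_1=\omega_2=0$, a contradiction. ∎

Let $H$ be a median of the numbers $\hat h(\iota P_i)$, $i\in S$. Each of the sets
$$S^-=\{i:\hat h(\iota P_i)\le H\},\qquad S^+=\{i:\hat h(\iota P_i)\ge H\}$$
contains at least half of $S$.

**Proposition 6.** *Suppose that $\varphi(P_i)=i$ and $|S|\ge c_0\sqrt N$, where $c_0=c_0(g,d)$ is large enough. Then*
$$h_A+\log N+h(F)\ll H,\qquad h(y_i)\ll H\quad(i\in S^-).$$

*Proof.* Each difference accounts for at most $|S^-|$ pairs $i<j$ in $S^-$. So some good difference $t$ accounts for at least $|S^-|^2/(3N)\ge c_0^2/12$ pairs. Lemma 5 gives $H>ch_A$. By (7), $h(y_i)\ll H$ on $S^-$.

To bound $\log N$ we use a version of Gallagher's larger sieve [Ga]. Since $\psi$ has bounded degree, we can choose $n\ge\sqrt N$ indices in $S^-$ with distinct $y_i$. Let
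$$\delta_v(y,y')=\frac{|y-y'|_v}{\max(1,|y|_v)\max(1,|y'|_v)}$$
be the chordal distance, extended to $\mathbb P^1$. Put $\epsilon=1/(4e^2)$, and for distinct chosen indices put
$$\lambda_v(i,j)=-\log\delta_v(y_i,y_j)-\epsilon\log|i-j|_v.$$
This is nonnegative at finite places and at least $-\log2-\epsilon\log N$ at infinite places. By the product formula,
$$\sum_vn_v\lambda_v(i,j)=h(y_i)+h(y_j)\ll H.$$

Let $v\mid p$, and scale $F$ to have Gauss norm $1$ at $v$. For all but boundedly many classes $a\bmod p$, the polynomial $F(a,Y)$ also has Gauss norm $1$. For such $a$, let $\zeta_1,\dots,\zeta_e\in\mathbb P^1(\mathbb C_v)$ be its roots as a binary form of degree $e$. If $i\equiv a\pmod p$, then
$$\prod_{l=1}^e\delta_v(y_i,\zeta_l)=\frac{|F(a,y_i)-F(i,y_i)|_v}{\max(1,|y_i|_v)^e}\le\frac1p.$$
So $y_i$ is within distance $p^{-1/e}$ of some $\zeta_l$.

The indices therefore fall into at most $ep$ cells within which $\lambda_v\ge(\log p)/e$, and boundedly many exceptional residue classes within which $\lambda_v\ge\epsilon\log p$. By Cauchy–Schwarz,
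$$\sum_{i\ne j}\lambda_v(i,j)\ge\Big(\frac{n^2}{e^2p+O(1)}-n\Big)\log p.$$
Summing over $p\le n$ with the estimates of Mertens and Chebyshev gives
$$2\max_i h(y_i)\ge\frac{\log n}{e^2}-\epsilon\log N-O(1)\ge\epsilon\log N-O(1).$$
Hence $\log N\ll H$. Lemma 3, applied to the points $(i,y_i)$ with $i\in S^-$, now gives $h(F)\ll H$. ∎

In proving Theorems A and B, we replace $\varphi$ by $(\varphi-a)/b$ at the outset. We may assume that $|S|\ge c_0\sqrt N$, since otherwise both theorems hold. We restrict all matrices to $S^+$. By (6), Lemma 4 and Proposition 6, we have
$$\operatorname{tr}G\gg H|S|,\qquad \sum_vn_v\log(1/\rho_{i,v})\ll H,\tag{8}$$
where the $\rho_{i,v}$ are the splitting radii at $x_i=i$ given by Lemma 4.

## 5. Proof of Theorem A

At each $v\mid p$, decrease the radii if necessary so that they are at most $p^{-\lfloor\log N/\log p\rfloor}$. The discs around distinct integers in $[1,N]$ are then disjoint at every place, and
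$$\beta_i\ll H+\sum_{p\le N}\log N\ll H+N.$$
Corollary 2 and (8) give
$$H|S|\ll R(H+N).\tag{9}$$

If $H\ge N$, then $|S|\ll R$, and hence $|S|^3\ll RN^2$. If $H<N$, Lemma 7 below and (9) give
$$|S|^3\ll NH|S|\ll RN^2.$$
It remains to prove that lemma, which is the only place where the degree of the number field matters. It uses the $p$-adic determinant method of Heath-Brown [HB], in the global form due to Salberger (see [Wa]).

**Lemma 7.** *In the situation of Theorem A, if $H<N$ then $|S|\ll\sqrt{NH}$.*

*Proof.* We may assume that $|S|$ exceeds a large constant.

*Step 1: descent to $\mathbb Q$.* The field $K'=\mathbb Q(y_i:i\in S^-)$ has bounded degree. It is therefore generated by boundedly many $y_i$, and it has a $\mathbb Q$-basis $(\lambda_j)$ with $h(\lambda_j)\ll H$. Extend each embedding $\sigma$ of $K'$ to $\overline{\mathbb Q}$.

The points $(i,(\sigma y_i)_\sigma)$ lie on the algebraic set defined by the equations $F^\sigma(X,Y_\sigma)=0$. This set has bounded degree and finite fibres over the $X$-line. So some irreducible curve $W$ in it contains $\gg|S|$ of the points.

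Since $e\ge2$, the functions $Y_\sigma$ on $W$ do not lie in $\overline{\mathbb Q}(X)$. The matrix $(\sigma\lambda_j)$ is invertible, so for some $j$ the function $Z=\sum_\sigma\sigma(\lambda_j)Y_\sigma$ does not lie in $\overline{\mathbb Q}(X)$ either. Its values at our points are the rational numbers $z_i=\operatorname{Tr}_{K'/\mathbb Q}(\lambda_jy_i)$, which have height $\ll H$.

The absolutely irreducible relation $\Phi(X,Z)=0$ on $W$ has bounded degree, and $q:=\deg_Z\Phi\ge2$. It vanishes at $(i,z_i)$ for all $i$ in a set $S'$ with $|S'|\gg|S|$. By Lemma 3 we may take $\Phi\in\mathbb Z[X,Z]$, with coefficients of size $\exp(O(H))$.

*Step 2: good primes.* Let $\mathcal D(X)\ne0$ be the product of the leading coefficient and the discriminant of $\Phi$ with respect to $Z$. Call $p$ *good* if $\Phi\bmod p$ is absolutely irreducible and $\mathcal D\not\equiv0\pmod p$.

By Noether's irreducibility forms [Sc, Ch. V, §2], all other primes divide a nonzero integer of size $\exp(O(H))$. Separating the primes $p\le H$ from the rest, we get
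$$\sum_{p\text{ not good}}\frac{\log p}p\le\log H+O(1).\tag{10}$$
For good $p$, Weil's bound shows that $\Phi$ has at most $p+O(\sqrt p)$ zeros in $\mathbb F_p^2$.

*Step 3: a determinant.* Write $z_i=s_i/t_i$ in lowest terms. For $l\ge1$ put $m=ql$, and consider the rows
$$\big(i^as_i^bt_i^{q-1-b}\big)_{0\le a<l,\ 0\le b<q}\in\mathbb Z^m\qquad(i\in S').$$
A nonzero polynomial with $\deg_X<l$ and $\deg_Z<q$ has a nonzero resultant with $\Phi$ with respect to $Z$, of degree at most $m+O(1)$. So it vanishes at no more than $m+O(1)$ of the points $(i,z_i)$.

We can therefore choose $m=|S'|-O(1)$ and $m$ rows with nonzero determinant $\Lambda$. We may assume $m\ge H$, since otherwise $m\le\sqrt{NH}$. Estimating the entries column by column gives
$$\log|\Lambda|\le\frac{m^2}{2q}\log N+O(mH)+\log m!\le\frac{m^2}{2q}\log N+O(m^2).\tag{11}$$

*Step 4: divisibility.* Fix $p$. Call a set of rows a *cell of width $w$* if there are vectors $V_{j,b}\in\mathbb Z_p^m$, for $j\ge0$ and $1\le b\le w$, such that each row is a convergent $\mathbb Z_p$-combination of the $p^jV_{j,b}$. The exterior product of $n$ rows in such a cell has valuation at least
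$$\sum_{s=0}^{n-1}\lfloor s/w\rfloor\ge\frac{n^2}{2w}-n.$$
If the rows are partitioned into cells of total width $w_p$, Cauchy–Schwarz gives
$$v_p(\Lambda)\ge\frac{m^2}{2w_p}-m.$$

The rows with $i\equiv\alpha\pmod p$ form a cell of width $q$, as one sees by expanding $i^a$ in powers of $i-\alpha$. So we can always take $w_p\le qp$.

Suppose now that $p$ is good and $p\nmid\mathcal D(\alpha)$. For $i\equiv\alpha$, the number $z_i$ is $p$-integral and reduces to a simple root of $\Phi(\alpha,Z)$. By Hensel's lemma, $z_i=\xi(i-\alpha)$, where $\xi\in\mathbb Z_p[[T]]$ depends only on $\alpha$ and that root. Hence the rows with a given reduction of $(i,z_i)$ form a cell of width $1$. Only boundedly many classes $\alpha$ have $p\mid\mathcal D(\alpha)$. So for good $p$ we can take $w_p\le p+O(\sqrt p)$.

Summing over $p\le m$ and using (10), we obtain
$$\log|\Lambda|\ge\frac{m^2}2\Big(\log m-\Big(1-\frac1q\Big)\log H\Big)-O(m^2).$$
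Comparison with (11) gives $m\ll N^{1/q}H^{1-1/q}\le\sqrt{NH}$. This proves the lemma and Theorem A. ∎

## 6. Proof of Theorem B

Start again from the radii in (8). At each finite place, replace every disc by the largest disc of the family that contains it. The resulting radii are admissible, and $\beta_i\ll H$.

Apply Proposition 1, and put $B'=B+J-G$. Then $B'$ is positive, $G_{ii}+B'_{ii}=\beta_i\ll H$, and
$$G_{ij}=-B'_{ij}-\sum_{v\nmid\infty}n_v\,\Pi_v(i,j)\log^+\frac{\rho_{i,v}}{|i-j|_v}\qquad(i\ne j).\tag{12}$$

Extend all matrices by zero to $\mathbb Z\times\mathbb Z$, and write $T[t]=\sum_iT_{i,i+t}$. If $T$ is positive, $u$ is a real even positive definite function on $\mathbb Z$, and $n\ge1$, then
$$\sum_{m\ge1}u(m)\,T[mn]\ge-\tfrac12u(0)\operatorname{tr}T.\tag{13}$$
Indeed, consider the matrix with entries $u((i-j)/n)$ when $n\mid i-j$, and $0$ otherwise. It is positive, so it pairs nonnegatively with $T$.

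Let $M=\lceil\sqrt N\rceil$ and $w(m)=\max(0,1-|m|/M)$. The function $w$ is positive definite, and so is $m\mapsto w(m)1_{q\mid m}$ for every $q\ge1$. Define
$$\mathcal L(T)=\sum_{m,n\ge1}w(m)w(n)\,T[mn].$$
This functional involves only off-diagonal entries. We estimate $\mathcal L(G\circ G)$ from both sides.

**Upper bound.** Multiply (12) by $G_{ij}$ and apply $\mathcal L$. By (13),
$$-\mathcal L(G\circ B')\le M\operatorname{tr}(G\circ B')\ll MH\operatorname{tr}G.$$

Now fix $v\mid p$. The matrix $\Pi_v$ is a sum of positive blocks $\Pi_{v,\Delta}$, one for each distinct disc $\Delta$. Fix such a disc, of radius $\rho\le1$, and put
$$T=G\circ\Pi_{v,\Delta},\qquad\ell(n)=-\log|n|_v,\qquad\theta(s)=\max(0,s+\log\rho).$$
We need a lower bound for
$$\Sigma_{v,\Delta}=\sum_{m,n\ge1}w(m)w(n)\,\theta\big(\ell(m)+\ell(n)\big)\,T[mn].$$

Write $\theta(\ell(m)+\ell(n))=\theta(\ell(n))+\eta_m(n)$. The function $\theta$ is convex, nondecreasing and $1$-Lipschitz, with $\theta(0)=0$. Hence $0\le\theta(\ell(n))\le\ell(n)$, and $\eta_m(n)$ is a nondecreasing function of $v_p(n)$ with values in $[0,\ell(m)]$. Therefore
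$$\eta_m(n)=\sum_{a\ge0}c_{m,a}1_{p^a\mid n},\qquad c_{m,a}\ge0,\qquad\sum_ac_{m,a}\le\ell(m).$$

For the part containing $\theta(\ell(n))$, fix $n$ and apply (13) to the sum over $m$. For the part containing $\eta_m(n)$, fix $m$ and apply (13) to the sum over $n$. This gives
$$\Sigma_{v,\Delta}\ge-\operatorname{tr}T\sum_{1\le n<M}\ell(n).$$

As $\Delta$ varies, the traces of the matrices $T$ sum to $\operatorname{tr}G$. Also $-\sum_{v\nmid\infty}n_v\log|n|_v=\log n$. So
$$\sum_{v,\Delta}n_v\Sigma_{v,\Delta}\ge-M\log M\operatorname{tr}G.$$
Since $\log M\ll H$ by Proposition 6, we conclude that
$$\mathcal L(G\circ G)\ll MH\operatorname{tr}G.\tag{14}$$

**Lower bound.** Fix $1\le n<M$. For $a\in\mathbb Z$, let $G_a$ be the restriction of $G$ to $\{a,a+n,\dots,a+(M-1)n\}$. At most $N+(M-1)^2\le2N$ of these matrices are nonzero. Each has rank at most $R$, and their traces sum to $M\operatorname{tr}G$. Two applications of Cauchy–Schwarz give
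$$M\sum_{m\in\mathbb Z}w(m)\,(G\circ G)[mn]=\sum_a\operatorname{tr}(G_a^2)\ge\frac1R\sum_a(\operatorname{tr}G_a)^2\ge\frac{M^2(\operatorname{tr}G)^2}{2NR}.$$

The term $m=0$ of the sum on the left is $\sum_iG_{ii}^2\ll H\operatorname{tr}G$. Remove it, multiply by $w(n)$, and sum over $n$, using $\sum_{n\ge1}w(n)=(M-1)/2$. We obtain
$$\mathcal L(G\circ G)\ge\frac{M(M-1)}{8NR}(\operatorname{tr}G)^2-O(MH\operatorname{tr}G).$$

Together with (14), this gives $\operatorname{tr}G\ll RH\sqrt N$. By (8), $|S|\ll R\sqrt N$. ∎

## 7. Proof of Theorem C

We first bound the cost of separating algebraic numbers by disjoint discs. The smoothing argument is that of Favre and Rivera-Letelier [FR].

**Lemma 8.** *Let $x_1,\dots,x_m$ be distinct algebraic numbers, with $m\ge2$. Put $\sigma_{i,v}=\min(1,\min_{j\ne i}|x_i-x_j|_v)$. Then*
$$\frac1m\sum_i\sum_vn_v\log(1/\sigma_{i,v})\le2\sum_ih(x_i)+2\log m+2.$$

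*Proof.* Let $\epsilon_v=1$ at finite places and $\epsilon_v=1/m$ at infinite places. We claim that
$$\sum_{i,j}\log\max(|x_i-x_j|_v,\epsilon_v)\le2m\sum_i\log^+|x_i|_v+2m\cdot1_{v\mid\infty}.$$
This is clear at finite places.

At an infinite place, let $\nu$ be the average of the uniform probability measures on the circles $|z-x_i|=1/m$. By subharmonicity, the left side is at most $m^2\iint\log|z-z'|\,d\nu\,d\nu$. The difference between $\nu$ and the uniform measure on the unit circle has nonnegative energy, which says that
$$\iint\log|z-z'|\,d\nu\,d\nu\le2\int\log^+|z|\,d\nu.$$
The claim follows because $\log^+|z|$ is $1$-Lipschitz.

Sum the claim over $v$ and subtract the product formula for the differences $x_i-x_j$. This gives
$$\sum_vn_v\sum_{i\ne j}\log^+\frac{\epsilon_v}{|x_i-x_j|_v}\le2m\sum_ih(x_i)+2m+m\log m.$$
Finally, $\log(1/\sigma_{i,v})\le\log(1/\epsilon_v)+\sum_{j\ne i}\log^+(\epsilon_v/|x_i-x_j|_v)$. ∎

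To prove Theorem C, assume that $N$ is large, so that $|S^\pm|\ge N/3$. The numbers $q^t$ with $0<t<N$ are distinct, so multiplication by $q^t$ is good for all but boundedly many such $t$. Some good $t$ is then the difference of $\gg N$ pairs in $S^-$. Lemma 5 and (7) give $1\le h_A\ll H$, and $h(y_i)\ll H$ on $S^-$.

Some interval of bounded length contains more than $(\deg F)^2$ elements of $S^-$. Choose $i_0$ in it, and rescale $\varphi$ so that $x_i:=\varphi(P_i)=q^{i-i_0}$. Lemma 3 gives $h(F)\ll H+h(q)$.

Choose $j\in S^-$ with $|j-i_0|\gg N$. Since $x_j$ is a root of the nonzero polynomial $F(X,y_j)$,
$$Nh(q)\ll h(x_j)\ll H+h(q).$$
As $N$ is large, $Nh(q)\ll H$. Hence $h(F)\ll H$. This remains true if we rescale using any other $i_0\in[1,N]$, since that changes $h(F)$ by $O(Nh(q))$.

Now choose an interval of length $\lceil\sqrt N\rceil$ that meets $S^+$ in a set $I$ of size $m\asymp\sqrt N$, and take $i_0\in I$. Then $\sum_{i\in I}h(x_i)\ll Nh(q)\ll H$.

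Take the radii of Lemma 4 at the points $x_i$, $i\in I$. Decrease them to at most $\sigma_{i,v}$ at finite places and at most $\sigma_{i,v}/2$ at infinite places. The discs are then disjoint, and by Lemma 8 the mean of the $\beta_i$ is $\ll H+\log N$. Corollary 2, (6) and the convexity of $1/\beta$ give
$$R\ge\sum_{i\in I}\frac{G_{ii}}{\beta_i}\gg\frac{mH}{H+\log N}\gg\frac{\sqrt N}{\log N}.$$
Theorem C follows. ∎

## 8. Proof of Corollary D

(1) The progression lies on a line $\ell\subset\mathbb P^n$. The set $f^{-1}(\ell)$ has dimension at most $1$ and is cut out by sections of the ample bundle $L=f^*\mathcal O(1)$. By Bézout's theorem it has boundedly many components, each of bounded degree. Apply Theorem B to the normalization of each one-dimensional component, with $\varphi$ the induced map to $\ell\cong\mathbb P^1$.

(2) By the Balog–Szemerédi–Gowers theorem, there is $X'\subset X$ with $|X'|\ge\kappa^{-O(1)}|X|$ and $|X'+X'|\le\kappa^{O(1)}|X'|$.

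The ambient group is torsion-free. So by Sanders [Sa, Theorem 1.1], $2X'-2X'$ contains a proper generalized progression of dimension $O(\log^6\kappa)$ and size at least $\exp(-O(\log^7\kappa))|X'|$. Its longest side is an arithmetic progression $Q$ whose length $N$ satisfies
$$\log|X|\ll(\log\kappa)^6\log(\kappa N).$$

The Plünnecke–Ruzsa inequality gives $|X'-Q|\le\kappa^{O(1)}|X'|$. Thus some translate of $Q$ contains at least $\kappa^{-O(1)}N$ points of $X'$. By (1), $N\ll\kappa^{O(1)}(r+1)^2$, and (2) follows. ∎
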